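# Semilinear invariants for nested Horn systems, and the decidability border for valence automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that emptiness is decidable for valence automata over a graph monoid exactly when the graph, ignoring loops, has no induced path or cycle on four vertices. We also prove that reachability is decidable for extended branching VASS, and hence that two-variable logic on data trees is decidable. Both results follow from one theorem: in a class of Horn clause systems over the natural numbers, every true semilinear safety property has a semilinear inductive invariant. The proof is based on amalgamation of runs and uses no earlier reachability algorithm.

## 1. Introduction

### Previous results

Let $\Gamma$ be a finite undirected graph, possibly with loops, and let $\Gamma^-$ be $\Gamma$ without its loops. The *graph monoid* $\mathbb M\Gamma$ has generators $a_v,\bar a_v$ for each vertex $v$. They satisfy $a_v\bar a_v=1$, and generators of adjacent vertices commute. A *valence automaton* over $\Gamma$ is a finite automaton whose edges also carry elements of $\mathbb M\Gamma$. An accepting path must have product $1$.

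Zetzsche [18] proved that emptiness is undecidable when $\Gamma^-$ has an induced four-vertex path $\mathsf{P4}$ or cycle $\mathsf{C4}$. He proved decidability for part of the remaining graphs. The open cases correspond to the class $\mathsf{SC}^+$ of storage mechanisms obtained by repeatedly building stacks and adding $\mathbb N$-counters. Anand, Schmitz, Schütze and Zetzsche [1] showed that, for every $\Gamma$, six further problems are solvable exactly when emptiness is decidable. They left open for which graphs this happens.

Reachability is known to be decidable for the following models:

- vector addition systems with states (VASS) [12], where Leroux [9] showed that semilinear invariants suffice;
- VASS with nested zero tests [14, 5];
- pushdown VASS, by Guttenberg, Keskin and Meyer [7], which is the first level of $\mathsf{SC}^+$;
- branching VASS, by Bizière, Leroux and Sutre [3], using semilinear invariants.

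To my knowledge, the full class $\mathsf{SC}^+$ has remained open. So has reachability for *extended* branching VASS. The latter is equivalent [8] to satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite data trees, a problem going back to [4].

### New results

A *Horn system* has finitely many predicates $X$, each with an arity $|X|\ge0$, and finitely many clauses
$$X(z)\leftarrow Y_1(y_1),\dots,Y_m(y_m),\quad (z,y_1,\dots,y_m)\in\Phi .$$
Here $m\ge0$, the variables are vectors over $\mathbb N$, and the set $\Phi$ is the *constraint*. A *model* is a family of sets $I_X\subseteq\mathbb N^{|X|}$ closed under the clauses.

The system is **nested** if every clause has the following *transfer property*:

> For all $j\le m$ and $i\le\min(|X|,|Y_j|)$, the set $\Phi$ is closed under adding $1$ to both $z(i)$ and $y_j(i)$.

The other coordinates are unrestricted. In particular, they may be tested for zero.

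**Theorem 1.** *Let $(R_X)$ be the least model of a nested system with semilinear constraints, and let $T_X\supseteq R_X$ be semilinear sets. Then there is a semilinear model $(I_X)$ with $I_X\subseteq T_X$ for all $X$. Consequently, it is decidable whether $R_X$ meets a given semilinear set.*

For the consequence, enumerate derivations and semilinear families in parallel. Whether a family is a model avoiding the given set is a sentence of Presburger arithmetic.

**Theorem 2.** *Emptiness is decidable for valence automata over $\Gamma$ if and only if $\Gamma^-$ has no induced $\mathsf{P4}$ or $\mathsf{C4}$. One algorithm works for all such graphs.*

By [1], the same condition therefore characterises each of the following properties:

- decidability of simultaneous unboundedness, of language boundedness, and of separability by piecewise testable languages;
- computability of downward closures and of priority downward closures;
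- effective regularity of unary languages.

**Theorem 3.** *Reachability for extended branching VASS is decidable. Hence so is satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite data trees.*

Theorem 1 also covers the four models listed above. It gives no complexity bound.

### Plan and conventions

Section 3 uses amalgamation to show that least models are asymptotically polyhedral. Section 4 deduces separation properties by Leroux's method. Section 5 constructs the invariants, and Section 6 derives Theorems 2 and 3.

We use standard facts about Presburger arithmetic, polyhedra and well-quasi-orders (wqos). Vectors are ordered componentwise, $e_i$ is a unit vector, and $\operatorname{supp}$ denotes the set of nonzero coordinates. For $Z\subseteq\mathbb Z^n$, we write $\overline{\operatorname{cone}}\,Z$ for the closed convex cone generated by $Z$.

## 2. Derivable sets

A set is *derivable* if it is a component of the least model of a nested system with semilinear constraints.

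To *pad* a system by $k$, put $k$ new coordinates in front of every predicate. In every clause, require the new coordinates of the head to be the sum of those of the body atoms. The result is nested, and its least model is $(\{0\}\times R_X)$.

**Lemma 4.**
*(a) Derivable sets include the semilinear sets and are closed under conjunction, disjunction and existential quantification.*
*(b) The least model of a nested system with derivable constraints consists of derivable sets.*

*Proof.* Take a nested system with semilinear constraints, and allow extra body atoms $D(y)$, with $D$ derivable, for which transfer is not required. We show that its least model is still derivable.

Add a system defining $D$, padded by at least the largest arity of the given system. It defines $D'=\{0\}\times D$. In a clause with head $X(z)$, replace $D(y)$ by $D'(u,y)$. Replace the head by $X(z+u')$, where $u'$ consists of the first $|X|$ coordinates of $u$. This establishes transfer for the new atom and keeps it for the others. It does not change the least model, since $u=0$. Part (a) follows.

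For (b), treat $\Phi$ as an extra atom and rewrite each clause as
$$X\Big(z+\sum_j v_j\Big)\leftarrow Y_1(y_1+v_1),\dots,Y_m(y_m+v_m),\ \Phi(z,y_1,\dots,y_m),$$
where $v_j\ge0$ is supported on the first $\min(|X|,|Y_j|)$ coordinates. The new clause has a semilinear constraint with transfer for the $Y_j$. It is equivalent to the old clause because $\Phi$ has the transfer property. ∎

## 3. The geometry of derivable sets

A set is *tame* if it is a finite union of sets $b+Z$, where $Z$ is a submonoid of $\mathbb Z^n$ and $\overline{\operatorname{cone}}\,Z$ is rational polyhedral.

**Theorem 5.** *Every derivable set is tame.*

For VASS this is due to Leroux [9], and for branching VASS to Bizière, Leroux and Sutre [2].

Fix a nested system with semilinear constraints. Write each constraint as a union of linear sets, add the transfer vectors to the periods of each, and split the clause accordingly. Every constraint now has the form $\{b+\sum_k\lambda(k)p_k:\lambda\in\mathbb N^l\}$, with the transfer vectors among the $p_k$.

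### 3.1 Embeddings and amalgamation

A *piece* is a finite tree whose nodes $v$ carry a clause and a coefficient vector $\lambda_v$. These determine an *output* $z$ and *inputs* $y_1,\dots,y_m$ of $v$, each tagged with its predicate. The $j$-th input must be the output of the $j$-th child. As an exception, at most one input in the piece, the *hole*, has no child.

We write $|v|$ for the arity of the output of $v$. The *top* of a piece is the output of its root. The *spine* is the path from the root to the node carrying the hole.

An *$a$-context* is a piece whose top and hole have arity $a$ and whose spine nodes have arity at least $a$. We also allow the empty context, whose top equals its hole. Write $c\Rightarrow c'$ if some $a$-context has hole $c$ and top $c'$. This relation is reflexive and transitive. By adding transfer vectors along the spine we can *shift* a context by any $u\in\mathbb N^a$. So $c\Rightarrow c'$ implies $c+u\Rightarrow c'+u$.

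Let $\sigma,\sigma'$ be pieces, both with a hole or both without. An *embedding* $\varphi:\sigma\to\sigma'$ is a map on nodes with three properties.

1. It sends the root to the root. If the hole of $\sigma$ is input $j$ of $w$, then the hole of $\sigma'$ is input $j$ of $\varphi(w)$.
2. The nodes $v$ and $\varphi(v)$ carry the same clause, and $\lambda_v\le\lambda_{\varphi(v)}$.
3. If $v$ is the $j$-th child of $u$, then $\varphi(v)$ lies in the subtree of the $j$-th child of $\varphi(u)$. All nodes on the path from that child to $\varphi(v)$ have arity at least $|v|$.

Thus a $|v|$-context, the *gap at $v$*, sits between $\varphi(u)$ and $\varphi(v)$. Embeddings compose. Property 3 is Friedman's gap condition [15]. The next two lemmas adapt arguments of [11, 10, 1].

**Lemma 6.** *Embedding is a wqo on pieces without holes. This remains true if nodes carry marks from a finite set that embeddings must preserve.*

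*Proof.* We prove this for all trees with boundedly many child positions and bounded arities, with node labels from an arbitrary wqo. In property 2 we then require equal arities and increasing labels.

Let $\mathcal T_a$ consist of the trees whose non-root nodes have arity at least $a$. We use downward induction on $a$, for all label sets simultaneously. For large $a$ these trees are single nodes.

Let $\mathcal S_a\subseteq\mathcal T_a$ consist of the trees with root arity $a$. On $\mathcal S_a$, write $\sigma\sqsubseteq\tau$ if $\sigma$ embeds into a subtree of $\tau$. We claim:

(∗) Let $\sigma_1,\sigma_2,\ldots\in\mathcal T_a$. If $\sqsubseteq$ is a wqo on their proper subtrees in $\mathcal S_a$, then some $\sigma_i$ embeds into a later $\sigma_j$.

To see this, cut off the maximal such subtrees and record them, with their positions, in the labels of their parents. The resulting trees lie in $\mathcal T_{a+1}$ and have labels from a wqo. So one embeds into a later one. This embedding extends to the original trees, because the arity condition above a node of arity $a$ holds automatically.

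If $\sqsubseteq$ were not a wqo on $\mathcal S_a$, there would be a minimal bad sequence. By Nash-Williams' argument [13], the proper subtrees in $\mathcal S_a$ of its members would form a wqo, contradicting (∗). Hence (∗) applies to every sequence in $\mathcal T_a$. ∎

**Lemma 7 (amalgamation).** *Given embeddings $\varphi_i:\sigma\to\sigma_i$ for $i=1,2$, there are a piece $\sigma_3$ and embeddings $\psi_i:\sigma_i\to\sigma_3$ with $\psi_1\varphi_1=\psi_2\varphi_2$. Under this composite, the increase of each $\lambda_v$ is the sum of its increases under $\varphi_1$ and $\varphi_2$.*

*Proof.* Give each node of $\sigma$ the sum of its two increases. Let $v$ be a non-root node with output $x$. Its gap $K_i$ in $\sigma_i$ has hole $x+r_i$ and top $x+s_i$, with $r_i,s_i\ge0$. As the new gap, take $K_2$ shifted by $r_1$, with $K_1$ shifted by $s_2$ above it:
$$x+r_1+r_2\ \Rightarrow\ x+r_1+s_2\ \Rightarrow\ x+s_1+s_2. \tag{1}$$
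The resulting piece arises from either $\sigma_i$ by increasing coefficients and inserting $a$-contexts above nodes of arity $a$. So both $\sigma_i$ embed into it. ∎

### 3.2 Sites and their cones

Fix a predicate $X$. A *run* is a piece without a hole whose top has predicate $X$. A *segment* of a run is a nonempty $a$-context inside it, for some $a$, whose spine nodes other than its root have arity greater than $a$.

An embedding of runs sends the root and the hole of a segment to the root and the hole of a segment, its *image*. Apply Lemma 6, marking the root and hole of a segment. We obtain a finite set $\mathcal B$ of runs such that:

- every run admits an embedding from a member of $\mathcal B$;
- every segment of every run is the image of a segment of a member of $\mathcal B$, under an embedding of runs.

An *extension* of $\tau\in\mathcal B$ is an embedding of $\tau$ into a run.

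Each $\tau\in\mathcal B$ has finitely many *sites*, defined as follows.

- For every node $v$, the subtree at $v$ is a *closed site* at $v$. If $v$ lies on the spine of a segment, then the part of that segment rooted at $v$ is also a closed site at $v$. The latter site has a hole.
- Each closed site at $v$ has an *open* version, which also includes the gap at $v$. We omit this version when the closed site is all of $\tau$ or a whole segment.

The *level* of a site at $v$ is the arity of its hole if it has one, and $|v|$ otherwise.

Under an extension $\varphi$, the *image* of a closed site is the subtree at $\varphi(v)$, cut at the image of the hole if there is one. The image of an open site also contains the gap at $v$. The *excess* of $\varphi$ at the site is the pair
$$(\text{increase of the top},\ \text{increase of the hole}).$$
The second component has dimension zero if there is no hole.

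Let $Z_\alpha$ be the set of excesses at the site $\alpha$. By Lemma 7 it is a monoid. The *size* of $y\in Z_\alpha$ is twice the least number of nodes in an image with excess $y$, plus one if $\alpha$ is open.

We also need the excesses that can be built without regard to the rest of the run. Let $v$ have output $x$ of arity $a$. For $r,s\in\mathbb Q_{\ge0}^a$, write
$$r\curvearrowright s\quad\text{if}\quad x+kr\Rightarrow x+ks\ \text{ for some integer }k\ge1.$$
By (1), this reflexive and transitive relation is a convex cone. Define rational convex cones $Y_\alpha\supseteq Z_\alpha$ as follows.

- If $\alpha$ is closed, $Y_\alpha$ is generated by the excesses of all embeddings of the piece $\alpha$ into other pieces.
- If $\alpha$ is the open version of $\beta$, then $Y_\alpha=\{(s,h): (r,h)\in Y_\beta\text{ and }r\curvearrowright s\text{ for some }r\}$.

By Lemma 7, all sufficiently divisible multiples of a vector in $Y_\alpha$ are realised by pieces.

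Finally, put
$$A_\alpha=\{y:\text{ for some }z\in Z_\alpha,\ \ y+\varepsilon z\in Y_\alpha\text{ for all rational }\varepsilon>0\}.$$
This is a convex cone containing $Y_\alpha$.

Let $z_\alpha$ be the sum of finitely many elements of $Z_\alpha$ that span its linear hull. For any $z\in Z_\alpha$ and small $\delta>0$, the vector $z_\alpha-\delta z$ lies in the cone generated by $Z_\alpha$. So $z_\alpha$ serves as the witness $z$ for every element of $A_\alpha$. In particular,
$$y+\varepsilon z_\alpha\in A_\alpha\text{ for all }\varepsilon>0\quad\Longrightarrow\quad y\in A_\alpha. \tag{2}$$

### 3.3 A finite system of cones

**Lemma 8.** *Each site $\alpha$ has a finite list of sites $\alpha_1,\dots,\alpha_m$, called its slots, and a rational polyhedral cone $\Pi_\alpha$ of nonnegative vectors $(y;u_1,\dots,u_m)$ with the following properties.*

- **(S)** *If $(y;u)\in\Pi_\alpha$ and $u_j\in A_{\alpha_j}$ for all $j$, then $y\in A_\alpha$.*
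- **(C)** *For every $y\in Z_\alpha$ there is $(y;u)\in\Pi_\alpha$ in which each $u_j$ is a sum, possibly empty, of elements of $Z_{\alpha_j}$ of smaller size than $y$.*
- **(T)** *If $i$ is at most the levels of both $\alpha$ and $\alpha_j$, then $\Pi_\alpha$ contains the vector with $y=(e_i,0)$, $u_j=(e_i,0)$, and zeros elsewhere.*

We call $y$ the *result* and the $u_j$ the *arguments*.

*Proof.* Let $\alpha$ be a site at $v$ in $\tau$. We define $\Pi_\alpha$ as a projection of the solution set of a homogeneous linear system. Each extension of $\tau$ will give a solution, which we call *actual*. A sum of actual solutions has its result in $Z_\alpha$ and its arguments in the $Z_{\alpha_j}$.

**Closed sites.** The slots are the open sites at the children of $v$ within $\alpha$. A rational vector $\lambda\ge0$ determines increases $\sum_k\lambda(k)p_k$ of the output and the inputs of $v$. These are the top components of the result and of the arguments. If the hole is an input of $v$, then $\lambda$ also determines the hole component of the result. Otherwise that component is copied from the argument containing the hole.

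An extension gives a solution by taking for $\lambda$ the increase of $\lambda_v$. This proves (C). The transfer vectors give (T).

If a solution has its arguments in the $Y_{\alpha_j}$, then its result is in $Y_\alpha$: scale it, realise the arguments by pieces, and attach these to $v$. Now let a solution $\xi$ have its arguments in the $A_{\alpha_j}$. Choose a sum $\pi$ of actual solutions whose $j$-th argument lies in $z_{\alpha_j}+Z_{\alpha_j}$ for every $j$. For all $\varepsilon>0$, the solution $\xi+\varepsilon\pi$ has its arguments in the $Y_{\alpha_j}$, and so its result is in $Y_\alpha$. This proves (S).

**Open sites.** Let $\alpha$ be the open version of $\beta$, and let $v$ have output $x$ of arity $a$. In any extension, cut the gap at $v$ into segments at its spine nodes of arity $a$. Call the values at the cuts, including both ends of the gap, *stations*.

Let $I$ be the set of coordinates that are unbounded over all stations of all extensions. Let $K$ be the finite set of segments of members of $\mathcal B$ that have, in some extension of $\tau$, one of the segments of this gap as an image. Each $\kappa\in K$ is a closed site. We need three observations.

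*(a) For $\kappa\in K$ and $z\in Z_\kappa$, some extension of $\tau$ has, among the segments of its gap at $v$, an image of $\kappa$ with excess in $z+Z_\kappa$.*

Let $\tau_\kappa\in\mathcal B$ be the run containing $\kappa$. Take embeddings $\tau\to\tau'$ and $\tau_\kappa\to\tau'$ witnessing $\kappa\in K$. Amalgamate the second with an extension of $\tau_\kappa$ that has excess $z$ at $\kappa$. The amalgam extends $\tau'$, hence $\tau$, and is as required.

*(b) The gaps are closed walks in a finite graph.*

Applying (a) to the multiples of $z$ shows that both components of any $z\in Z_\kappa$ are supported in $I$. Similarly, if a gap leads from $x+r$ to $x+s$, then amalgamating its extension with itself shows that $r$ and $s$ are supported in $I$.

Take as vertices the stations with their coordinates in $I$ erased. Each $\kappa\in K$ is then an edge from the vertex of its hole to the vertex of its top. Every gap gives a closed walk at the vertex of $x$, and every edge lies on such a walk.

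*(c) There are $(r^*,h^*)\in Z_\beta$, $(s^*,h^*)\in Z_\alpha$, and a vector $u^*\ge0$ that is positive on $I$, such that $r^*\curvearrowright u^*\curvearrowright s^*$.*

This is Leroux's intraproduction argument [9]. Let $i\in I$. By Dickson's lemma there are stations $c$ and $c+u$ with the same predicate, where $u\ge0$ and $u(i)>0$. They occur in gaps
$$x+r\Rightarrow c\Rightarrow x+s\qquad\text{and}\qquad x+r'\Rightarrow c+u\Rightarrow x+s'.$$
Shifting gives
$$x+r+r'\Rightarrow c+u+r\Rightarrow x+s+u+r\Rightarrow c+u+s\Rightarrow x+s+s'.$$
Thus $r+r'\curvearrowright r+u+s\curvearrowright s+s'$. Summing over $i\in I$ proves (c).

Now we define $\Pi_\alpha$. The slots are $\beta$ and the elements of $K$. The result is $(s,h)$, the argument for $\beta$ is $(r,h)$, and the argument for $\kappa$ is $(t_\kappa,h_\kappa)$. There is an auxiliary variable $m_\kappa$ for each $\kappa$. All variables are nonnegative. We require that $(m_\kappa)$ is a circulation in the graph of (b), that each $h_\kappa$ is supported in $I$, and that
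$$s-r=\sum_{\kappa\in K}\Big(m_\kappa\big(\operatorname{top}(\kappa)-\operatorname{hole}(\kappa)\big)+t_\kappa-h_\kappa\Big).$$

Given an extension, represent each segment of its gap as an image of some $\kappa$. Let $m_\kappa$ count these images and let $(t_\kappa,h_\kappa)$ be the sum of their excesses. Every such choice gives an actual solution, and (C) follows. Property (T) is immediate.

For (S), let a solution $\xi$ have its arguments in the cones $A_{\alpha_j}$. By (a), there is a sum $\pi$ of actual solutions in which all $m_\kappa$ are positive and each argument lies in $z_{\alpha_j}+Z_{\alpha_j}$. Fix $\varepsilon>0$, and let $r,s,h,m_\kappa,t_\kappa,h_\kappa$ be the components of $\xi+\varepsilon\pi$. Its arguments lie in the cones $Y_{\alpha_j}$.

Choose $k\ge1$ such that $k(\xi+\varepsilon\pi)$ is integral and each $k(t_\kappa,h_\kappa)$ is the excess of an embedding $\kappa\to\kappa^+$. By Euler's theorem, some closed walk at the vertex of $x$ uses each edge $\kappa$ exactly $km_\kappa$ times. Replace one occurrence of each $\kappa$ by the $a$-context $\kappa^+$.

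Start from $x+w$, where $w$ is large on $I$ and zero elsewhere, and stack shifted copies of these contexts along the walk. This is possible because the current value always dominates the hole of the next context. On $I$ this holds because $w$ is large. Outside $I$ it holds because there $h_\kappa=0$ and $t_\kappa\ge0$. We obtain $w\curvearrowright w+k(s-r)$.

Choose an integer $l\ge1$ with $w/(kl)\le\varepsilon u^*$. By scaling and shifting, $y\curvearrowright y+(s-r)/l$ for all $y\ge\varepsilon u^*$. Using this $l$ times along the line from $r+\varepsilon u^*$ to $s+\varepsilon u^*$, and using (c), we get
$$r+\varepsilon r^*\ \curvearrowright\ r+\varepsilon u^*\ \curvearrowright\ s+\varepsilon u^*\ \curvearrowright\ s+\varepsilon s^*.$$
Since $(r,h)+\varepsilon(r^*,h^*)\in Y_\beta$, it follows that $(s,h)+\varepsilon(s^*,h^*)\in Y_\alpha$. This vector is the result of $\xi$ plus $\varepsilon$ times a fixed element of $Z_\alpha$. So the result of $\xi$ is in $A_\alpha$. ∎

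### 3.4 Eliminating recursion

*Proof of Theorem 5.* We process the sites in order of decreasing level. Among sites of equal level, those with holes come first. We maintain (S) and (C) for all sites, and (T) for the unprocessed ones. We also maintain that no processed site occurs as a slot.

To process $\alpha$, we first remove $\alpha$ from its own slots. Suppose that exactly its first $m\ge1$ slots equal $\alpha$.

We claim that $\alpha$ has no hole. In the slot graph of Lemma 8, $\alpha$ lies on a cycle whose other sites are already processed. Suppose it has a hole of arity $\ell$. Following the cycle backwards, we climb the spine of its segment and then reach an open site at a node of arity $\ell$. That site either has no hole and level $\ell$, or has a hole and level below $\ell$. In both cases it comes after $\alpha$ in our order, a contradiction.

So (T) applies to all coordinates of the first $m$ slots. Replace $\Pi_\alpha$ by the cone of all vectors
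$$(y';u_{m+1},u_{m+2},\dots),\qquad y'=y-u_1-\dots-u_m,$$
such that $(y;u)\in\Pi_\alpha$, $y'\ge0$, and $\operatorname{supp}u_j\subseteq\operatorname{supp}z_\alpha$ for $j\le m$. This cone is rational polyhedral and satisfies (T).

*Property (C).* We use induction on the size of $y\in Z_\alpha$. Take the old vector $(y;u)$ given by (C). The arguments $u_1,\dots,u_m$ are sums of smaller elements of $Z_\alpha$, so they are supported in $\operatorname{supp}z_\alpha$. For each of these smaller elements, add to $(y;u)$ the old vector underlying its new representation. The total is an old vector whose new result is $y$, and its remaining arguments have the required form.

*Property (S).* Let $(y;u)$ and $y'$ be as above, with $u_j\in A_{\alpha_j}$ for $j>m$. Choose a rational $\delta>0$ with $\delta u_j\le z_\alpha/m$ for all $j\le m$.

Suppose that $w\in A_\alpha$ and $w\ge z_\alpha$. Add vectors from (T) to $\delta(y;u)$ so that each of the first $m$ arguments becomes $w/m$. The result becomes $w+\delta y'$. By the old (S), $w+\delta y'\in A_\alpha$, and this vector is again at least $z_\alpha$.

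Starting from $w=z_\alpha$, we get $z_\alpha+k\delta y'\in A_\alpha$ for all $k$. Hence $y'+\varepsilon z_\alpha\in A_\alpha$ for all $\varepsilon>0$, and $y'\in A_\alpha$ by (2).

To finish processing $\alpha$, substitute $\Pi_\alpha$ into every slot equal to $\alpha$ in the other cones, using fresh arguments for each occurrence. This preserves polyhedrality, (S) and (C). It preserves (T) for the unprocessed sites, because their levels are at most that of $\alpha$.

In the end no slots remain, so $Z_\alpha\subseteq\Pi_\alpha\subseteq A_\alpha$ for every site. For the site consisting of a whole run $\tau\in\mathcal B$, the cone $Y_\tau$ is generated by $Z_\tau$. Hence $A_\tau\subseteq\overline{\operatorname{cone}}\,Z_\tau$. So $\overline{\operatorname{cone}}\,Z_\tau$ is the closure of $\Pi_\tau$, which is rational polyhedral. Finally,
$$R_X=\bigcup_{\tau\in\mathcal B}\big(\operatorname{top}(\tau)+Z_\tau\big).\qquad∎$$

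## 4. Separation

This section follows Leroux [9].

**Lemma 9.** *Let $Z\subseteq\mathbb Z^n$ be a monoid, let $g\in Z-Z$, and let $w$ be an integer vector in the relative interior of $\overline{\operatorname{cone}}\,Z$. Then $g+tw\in Z$ for all sufficiently divisible $t\ge1$.*

*Proof.* Write $g=z_1-z_2$ with $z_1,z_2\in Z$. For a small rational $\varepsilon>0$, the vector $w-\varepsilon z_2$ lies in the convex cone generated by $Z$. So, for sufficiently divisible $t$, we have $tw=sz_2+z$ with an integer $s\ge1$ and $z\in Z$. Then $g+tw=z_1+(s-1)z_2+z\in Z$. ∎

The *dimension* of a set is the least $k$ such that finitely many $k$-dimensional affine subspaces cover it. The empty set has dimension $-1$. The dimension of a monoid is that of its linear hull.

For a tame set $P=\bigcup_i(b_i+Z_i)$, put
$$\operatorname{lin}P=\bigcup_i\Big(b_i+\big((Z_i-Z_i)\cap\overline{\operatorname{cone}}\,Z_i\big)\Big).$$
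This is a semilinear superset of $P$.

**Lemma 10.** *If $P,P'$ are disjoint tame sets of dimension at most $k$, where $k\ge0$, then $\operatorname{lin}P\cap\operatorname{lin}P'$ has dimension less than $k$.*

*Proof.* We may assume $P=b+Z$ and $P'=b'+Z'$. Suppose the intersection has dimension $k$. Then $Z$ and $Z'$ span the same $k$-dimensional space $V$.

Suppose the two cones have disjoint interiors in $V$. Then a nonzero rational linear form on $V$ is nonnegative on one cone and nonpositive on the other. It takes finitely many values on the intersection, contradicting the dimension.

So some integer vector $w$ lies in both interiors. For $x$ in the intersection, Lemma 9 gives a $t$ with $x+tw\in P\cap P'$, a contradiction. ∎

**Lemma 11.** *Let $\preceq$ be a derivable preorder on a semilinear set $U$. Let $P,P'\subseteq U$ be derivable, with no $p\preceq p'$ for $p\in P$ and $p'\in P'$. Then some semilinear set closed under $\preceq$-successors contains $P$ and avoids $P'$.*

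*Proof.* Call a pair $(S,S')$ of semilinear subsets of $U$ *safe* if no element of $P\cup S$ has a successor in $P'\cup S'$. The pair $(\emptyset,\emptyset)$ is safe. Choose a safe pair for which $H=U\setminus(S\cup S')$ has least dimension, and suppose $H\neq\emptyset$.

Let $F$ be the set of successors of $P\cup S$ in $H$, and put $S_1'=S'\cup(H\setminus\operatorname{lin}F)$. Let $B$ be the set of predecessors of $P'\cup S_1'$ in $H$, and put $S_1=S\cup(H\setminus\operatorname{lin}B)$. Both $F$ and $B$ are derivable, hence tame.

The pair $(S,S_1')$ is safe, so $F\cap B=\emptyset$ and $(S_1,S_1')$ is safe. The remainder of this last pair lies in $\operatorname{lin}F\cap\operatorname{lin}B$. By Lemma 10 this contradicts minimality. So $H=\emptyset$, and $S$ is the required set. ∎

**Corollary 12.** *If a product $P_1\times\dots\times P_m$ of derivable sets avoids a derivable set $D$, then so does a product of semilinear supersets of the $P_j$.*

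*Proof.* The set of $x_1$ that can be completed to a point of $D$ by elements of $P_2,\dots,P_m$ is derivable and disjoint from $P_1$. Apply Lemma 11, with equality as the preorder, to enlarge $P_1$. Repeat for the other factors. ∎

## 5. Constructing invariants

We prove the following statement by induction on $d$. It implies Theorem 1.

> $\mathrm H(d)$: The first assertion of Theorem 1 holds for nested systems with derivable constraints and at most $d$ distinct arities.

The case $d=0$ is vacuous. **Assume $\mathrm H(d)$ throughout this section.** We will regard the predicates of higher arity as a device that generates rules for the predicates of least arity.

### 5.1 Modules and rule sets

A *module* is a Horn system with derivable constraints and two special predicates. The predicate $\mathsf{In}$ occurs only in bodies, and $\mathsf{Out}$ occurs only in heads. The other, *ordinary*, predicates have at most $d$ distinct arities. Transfer is required only between ordinary heads and ordinary body atoms.

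**Lemma 13.** *Consider the least model of a module in which $\mathsf{In}$ is a derivable set $P$. For each predicate $Y\ne\mathsf{In}$, let $T_Y$ be a semilinear superset of its interpretation. Then there is a semilinear model in which $\mathsf{In}$ contains $P$ and every other $Y$ is contained in $T_Y$.*

*Proof.* Fold the atoms $\mathsf{In}(y)$ into the constraints as $y\in P$. The clauses with ordinary heads then form a nested system with derivable constraints. Its least model is derivable by Lemma 4.

Apply Corollary 12 to each clause with head $\mathsf{Out}$, and intersect the resulting sets. This yields a semilinear $S\supseteq P$ and lets us shrink the ordinary $T_Y$. These clauses then hold when $\mathsf{In}$ is $S$ and each other $Y$ is $T_Y$.

By $\mathrm H(d)$, there are semilinear sets $I_Y\subseteq T_Y$ that satisfy the clauses with ordinary heads when $\mathsf{In}$ is $P$. Apply Corollary 12 to these clauses to shrink $S$ so that they also hold when $\mathsf{In}$ is $S$. ∎

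A *rule* $(z;y_1,\dots,y_m)$ has a head $z$ and an unordered body. A module *presents* the set of all rules for which $\mathsf{Out}(z)$ has a derivation whose $\mathsf{In}$-leaves are $y_1,\dots,y_m$. From now on, a **rule set** means a set of rules presented by a module. Its bodies may have unbounded length.

The following operations turn a rule set into a rule set:

- restricting heads or body elements to derivable sets, or renaming them by a semilinear bijection;
- deleting from the bodies the elements that lie in a semilinear set;
- attaching tags from a finite set, where the tags allowed in the body depend on the tag of the head;
- adding a semilinear set of rules with empty body.

Indeed, each operation only alters how $\mathsf{In}$ and $\mathsf{Out}$ are used, in finitely many copies of the module. The ordinary arities do not change.

For a rule set $\Delta$, let $\Delta(P)$ be the set of heads of rules with body in $P$. Write $y\to_P z$ if some rule has head $z$ and a body consisting of $y$ together with elements of $P$.

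**Lemma 14 (continuity).** *Let $P$ be derivable. Then $\Delta(P)$ and $\to_P$ are derivable. Every semilinear superset of $\Delta(P)$ contains $\Delta(S)$ for some semilinear $S\supseteq P$. The same holds for $\to_P$ and $\to_S$.*

*Proof.* For $\Delta(P)$ this follows from Lemmas 4 and 13.

For $\to_P$, pad the ordinary predicates. Allow an atom $\mathsf{In}(y)$ to be *selected*: the atom is deleted, and $(y,1)$ is added to the new coordinates. At $\mathsf{Out}$, require that the counting coordinate equals $1$, and output $y$ together with $z$. The resulting rule set maps every set $P$ to $\to_P$, so the first case applies. ∎

A set $I$ is *closed* under $\Delta$ if $\Delta(I)\subseteq I$. Let $\operatorname{lfp}\Delta$ be the least closed set. Call $\Delta$ **good** if $\operatorname{lfp}\Delta$ is derivable and every semilinear superset of it contains a semilinear closed set.

**Lemma 15 (splitting).** *Let $\Delta$ be a rule set on a disjoint union $U_0\sqcup U_1$ of semilinear sets. Suppose that rules with head in $U_0$ have their bodies in $U_0$. Let $\Delta_0$ consist of these rules, and put $R_0=\operatorname{lfp}\Delta_0$. Form $\Delta_1$ from the rules with head in $U_1$ and body in $R_0\cup U_1$, by deleting the body elements in $U_0$. If $\Delta_0$ and $\Delta_1$ are good, then so is $\Delta$.*

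*Proof.* We have $\operatorname{lfp}\Delta=R_0\cup\operatorname{lfp}\Delta_1$. Given a semilinear superset $T$, choose a semilinear $\Delta_1$-closed set $I_1\subseteq T\cap U_1$.

Then $\Delta(R_0\cup I_1)\subseteq U_0\cup I_1$. By continuity, $\Delta(S)\subseteq U_0\cup I_1$ for some semilinear $S\supseteq R_0\cup I_1$. Choose a semilinear $\Delta_0$-closed set $I_0\subseteq S\cap T\cap U_0$. The set $I_0\cup I_1$ is closed under $\Delta$. ∎

### 5.2 Monotone rule sets

A *space* $U$ is a finite disjoint union of nonempty *cells*
$$U_q=\mathbb N^n\cap(c_q+G),$$
where $G$ is a subgroup of $\mathbb Z^n$. The *state* $q$ is encoded as an extra coordinate, which we ignore in vector arithmetic. The *rank* of $U$ is the rank of $G$. Elements are compared componentwise, and only within a cell.

Put $G^+=G\cap\mathbb N^n$. A rule set $\Delta$ on $U$ is *monotone* if
$$(z;y,\dots)\in\Delta\ \text{ and }\ v\in G^+\quad\Longrightarrow\quad(z+v;y+v,\dots)\in\Delta. \tag{3}$$

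**Lemma 16.** *If $\Delta$ is monotone, then $R=\operatorname{lfp}\Delta$ and the reflexive transitive closure $\to_R^*$ are derivable.*

*Proof.* Pad the ordinary predicates by $n$, and introduce a predicate $X_q$ of arity $n$ for each state. Replace an atom $\mathsf{In}(q,y)$ by $X_q(y+v)$, where $v\in\mathbb N^n$ is added to the new coordinates of the head. Replace a head $\mathsf{Out}(q,z)$ by $X_q(z+u)$, where $u$ is the vector so accumulated.

The resulting system is nested. It applies exactly the rules $(z+\sum v_j;\,y_1+v_1,\dots,y_m+v_m)$ with $(z;y_1,\dots,y_m)\in\Delta$ and $v_j\in\mathbb N^n$. By induction on derivations, $y_j+v_j\in R$, so $v_j\in G^+$ and the shifted rule lies in $\Delta$. Thus the $X_q$ define $R$.

For $\to_R^*$, use predicates $X_{pq}$ of arity $2n$. Take the facts $X_{pp}(x,x)$ for $x\in U_p$, and the clauses
$$X_{pq'}(x,z+v)\leftarrow X_{pq}(x,y+v),\quad (q,y)\to_R(q',z),\quad v\in\mathbb N^n.$$
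Again $v\in G^+$ in every derivation. Lemma 4(b) applies to both systems. ∎

**Proposition 17.** *Every monotone rule set on a space is good.*

We use induction on the rank, and for a fixed rank on the number of states. A space of rank $0$, or without states, is finite, and the claim is then trivial. Fix $r\ge1$ and assume the proposition for all ranks below $r$.

### 5.3 Two ways to lower the rank

Let $U$ be a space of rank at most $r$. Call $v\in G^+$ *positive* if $\operatorname{supp}v=\operatorname{supp}G$. For positive $v$, every ray $x+\mathbb Nv$ is cofinal in its cell. A downward closed set $D\subseteq U$ is *thin* if it contains no such ray.

For a set $J$ of coordinates, the *$J$-slice* through $x$ consists of the points of its cell that agree with $x$ outside $J$. It equals $\mathbb N^n\cap(x+G_J)$, where $G_J=\{g\in G:\operatorname{supp}g\subseteq J\}$.

A thin set $D$ is the union of finitely many slices, each with a specified index set $J$, such that:

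- **(i)** each $J$ is the support of a vector in $G^+$, and $G_J$ has rank below $r$;
- **(ii)** if $v\in G^+$ and $x+\mathbb Nv\subseteq D$, then $x$ lies in one of the slices with $J\supseteq\operatorname{supp}v$.

To see this, write $D$ as a finite union of ideals, that is, directed downward closed sets. Let $J$ be the set of unbounded coordinates of one ideal. The ideal has an element $x_0$ attaining its maximum in every other coordinate. It consists of all points of the cell that are at most $x_0$ outside $J$. So it is a finite union of $J$-slices.

The ideal also contains a point $x_0+v$ with $v\in G^+$ and $\operatorname{supp}v=J$. Thinness gives $J\neq\operatorname{supp}G$, so $G_J\ne G$. Since $G/G_J$ is torsion-free, the rank drops. For (ii), take an ideal containing infinitely many points of the ray.

Let $\hat D$ be the disjoint union of these slices. A copy $\hat x\in\hat D$ of $x$ is a *lift* of $x$, and $J(\hat x)$ is the index set of its slice. For each $J$, the $J$-slices form a space of rank below $r$.

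**Lemma 18.** *Let $\Delta$ be a rule set on a thin set $D$ that satisfies (3) whenever $y+v\in D$. Then $\Delta$ is good.*

*Proof.* Let $\hat\Delta$ consist of all lifts $(\hat z;\hat y_1,\dots,\hat y_m)$ of rules of $\Delta$ with $J(\hat y_j)\subseteq J(\hat z)$ for all $j$. Order the index sets linearly, extending inclusion, and apply Lemma 15 repeatedly. Each stratum gives a monotone rule set on a space of rank below $r$. Hence $\hat\Delta$ is good.

Consider a rule of $\Delta$ and any lifts $\hat y_j$ of its body. Choose $v_j\in G^+$ with support $J(\hat y_j)$. By (3), $z+\mathbb N\sum_jv_j\subseteq D$. By (ii), some lift of $z$ completes these lifts to a rule of $\hat\Delta$.

So the projection $\hat D\to D$ sends closed sets to closed sets, and it sends $\operatorname{lfp}\hat\Delta$ onto $\operatorname{lfp}\Delta$. The claim follows. ∎

**Lemma 19.** *Let $\Delta$ be monotone on $U$. If $R=\operatorname{lfp}\Delta$ contains an upward closed set that meets every cell, then $\Delta$ is good.*

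*Proof.* By Lemma 16, $R$ is derivable. Let $A$ be the largest upward closed subset of $R$. Then $D=U\setminus A$ is thin.

This time, let $\hat\Delta$ consist of the lifts of rules within $D$ that satisfy $J(\hat y_j)\supseteq J(\hat z)$ for all $j$. It is good by the same argument as before, with the order on index sets reversed.

Call a pair $(y,z)$ *compatible* if, for every lift $\hat z$ of $z$, there is a lift $\hat y$ of $y$ with $J(\hat y)\supseteq J(\hat z)$. This is a semilinear condition.

Every step $y\to_Rz$ is compatible. Indeed, let $v\in G^+$ have support $J(\hat z)$, so that $z+\mathbb Nv\subseteq D$. If $y+tv\in A$, then monotonicity puts every point above $z+tv$ in $R$. This gives $z+tv\in A$, which is false. So $y+\mathbb Nv\subseteq D$, and (ii) applies.

Let $T\supseteq R$ be semilinear. By continuity we may shrink $T$ so that every step $y\to_Tz$ is compatible. The set $\operatorname{lfp}\hat\Delta$ projects into $R$. So there is a semilinear $\hat\Delta$-closed set $\hat I$ that projects into $T$. Put
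$$I=\{x\in U:\text{ all lifts of }x\text{ lie in }\hat I\}.$$
The points without lifts are those of $A$, so $I\subseteq T$.

Take a rule with body in $I$ and a lift $\hat z$ of its head. By compatibility, the body has lifts that form a rule of $\hat\Delta$ with head $\hat z$. These lifts lie in $\hat I$, so $\hat z\in\hat I$. Thus $I$ is closed. ∎

### 5.4 Proof of Proposition 17

Let $\Delta$ be monotone on a space $U$ of rank $r$. Put $R=\operatorname{lfp}\Delta$ and write $\to$ for $\to_R$.

**Step 1. We may assume that positive vectors exist and that every point lies below a point of $R$.**

The downward closure $D$ of $R$ is semilinear, and it is closed by monotonicity. So it suffices to treat the restriction of $\Delta$ to $D$.

Let $U_1$ be the union of the cells in which $D$ contains a positive ray. These cells lie entirely in $D$, and $U_0=D\setminus U_1$ is thin. A rule within $D$ that has a body element in $U_1$ has its head in $U_1$, as we see by shifting that element along a positive ray.

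Apply Lemma 15. The lower part is good by Lemma 18. If $U_1\ne U$, the upper part is monotone on a space with fewer states, and we are done. So assume $U_1=U$.

Each cell is now directed. We say that a property holds for *large* points of a cell if it holds whenever all coordinates in $\operatorname{supp}G$ are large enough.

**Step 2. We may assume that the state graph is strongly connected and that some rule has at least two body elements.**

The state graph has an edge from $q$ to $q'$ if some rule has a body element in $U_q$ and its head in $U_{q'}$. If it is not strongly connected, Lemma 15 reduces the claim to two spaces with fewer states.

Suppose all bodies have at most one element, and let $T\supseteq R$ be semilinear. Apply Lemma 11 to the preorder $\to^*$ and the sets $\Delta(\emptyset)$ and $U\setminus T$. This gives a semilinear closed subset of $T$.

**Step 3. Large points of $R$ give cycles.**

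A *displacement* from $q$ to $q'$ is a vector $\delta=z-x$ with $x\in U_q$, $z\in U_{q'}$ and $x\to^*z$. By monotonicity, $x'\to^*x'+\delta$ then holds for all large $x'\in U_q$. So displacements add along paths of states.

Every edge of the state graph gives a displacement, since the other body elements of its rule can be raised into $R$. Hence there are displacements between any two states. Fix a state $o$, and let $M$ be the monoid of displacements from $o$ to $o$.

Take a rule $(z;y_1,y_2,\dots)$ with its further body elements raised into $R$. Connect $o$ to the states of $y_1$ and $y_2$, and the state of $z$ to $o$, by displacements. We obtain a constant vector $c$ such that
$$x\to^*x+y+c\in U_o\qquad\text{for all large }x,y\in U_o\text{ with }y\in R.$$
Choose $\theta\in R\cap U_o$ so large that this holds for $x,y\ge\theta$ and that $v_0=\theta+c$ is positive. Then
$$\theta\to^*\theta+v_0,\qquad\text{and}\qquad y+c\in M\ \text{ for all }y\in R\text{ with }y\ge\theta. \tag{4}$$

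**Step 4. We may assume that every point of $R$ leads to a point above $\theta$.**

Let $U^+=\{x: x\to^*y\text{ for some }y\ge\theta\}$. This set is upward closed and meets every cell, so its complement is thin.

A rule with head in $U^+$ has every body element in $U^+$. To see this for one element, raise the others into $R$. The head increases, so it stays in $U^+$.

Apply Lemma 15 with $U_0=U^+$. The upper part satisfies the hypothesis of Lemma 18, since a shifted rule with a body element outside $U^+$ has its head outside $U^+$. It remains to treat the rules with head in $U^+$.

These form a monotone rule set on $U$ with least closed set $R\cap U^+$. We replace $\Delta$ by this rule set. Steps that end in $U^+$ are unaffected, so the displacements and (4) are unchanged. We now have $R\subseteq U^+$.

**Step 5. Potentials.**

By Lemma 16 and Theorem 5, $M$ is a linear image of a tame set. So it is tame, say $M=\bigcup_i(b_i+Z_i)$.

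The cone $C=\overline{\operatorname{cone}}\,M$ contains each $\overline{\operatorname{cone}}\,Z_i$. Conversely, each $m\in M$ has infinitely many multiples in some $b_i+Z_i$, so it lies in $\overline{\operatorname{cone}}\,Z_i$. Thus $C$ is generated by these cones and is rational polyhedral. Write
$$C=\{v\in\operatorname{span}M: f_1(v),\dots,f_k(v)\ge0\},$$
where $k\ge0$ and the $f_i$ are integer linear forms, none vanishing on all of $M$. The relative interior $C^\circ$ is given by the strict inequalities.

Let $\mu_i(q)$ be the least value of $f_i$ on displacements from $o$ to $q$. It exists because adding a fixed displacement from $q$ to $o$ gives an element of $M$. For $x\in U_q$, put
$$F_i(x)=f_i(x)-\mu_i(q)+N_0,$$
where the integer $N_0$ is chosen below. Since displacements add,
$$y\to z\quad\Longrightarrow\quad F_i(y)\le F_i(z). \tag{5}$$

Let $G'=M-M\subseteq G$. Fix a displacement $\delta_q$ from $o$ to each state $q$, and put
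$$W=\bigsqcup_q\{x\in U_q:\ x-\theta-\delta_q\in G',\ \ F_1(x),\dots,F_k(x)\ge0\}.$$

We claim that $R\subseteq W$ if $N_0$ is large enough. The set $U^+$ has finitely many minimal elements. So each $x\in R\cap U_q$ satisfies $x\to^*x+\delta\ge\theta$ for a displacement $\delta$ from a fixed finite set. By (4), $x+\delta+c\in M$. This bounds each $f_i(x)$ from below, and it gives
$$x-\theta-\delta_q=(x+\delta+c)-v_0-(\delta_q+\delta)\in G'.$$

**Step 6. Let $w\in G'\cap\mathbb N^n\cap C^\circ$. Then every large $x\in W$ satisfies $x+tw\in R$ for some $t\in\mathbb N$.**

We pump up and down, as in [12]. By Lemma 9, $t_0w-v_0\in M$ for some $t_0$ independent of $x$. Let $x\in W\cap U_q$ be large, and put $x'=x-\delta_q\in U_o$. By Lemma 9 again, $x'-\theta+t_1w\in M$ for some $t_1$. For a sufficiently large integer $s$,
$$\theta\ \to^*\ \theta+sv_0\ \to^*\ x'+t_1w+sv_0\ \to^*\ x'+(t_1+st_0)w\ \to^*\ x+(t_1+st_0)w.$$
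The first part uses (4). The second is possible because $s$ is large. The third applies the displacement $t_0w-v_0$ exactly $s$ times, always at points above the large point $x'$. The last applies $\delta_q$. Since $\theta\in R$, the final point is in $R$.

**Step 7. Adding an upward closed set.**

Let $T\supseteq R$ be semilinear. By continuity and (5), we may shrink $T$ so that
$$T\subseteq W,\qquad\Delta(T)\subseteq W,\qquad y\to_Tz\ \Longrightarrow\ F_i(y)\le F_i(z)\text{ for all }i.$$

Write $W\setminus T$ as a finite union of linear sets $S$, each within one cell. The periods of $S$ lie in $G'\cap\mathbb N^n\cap C$. Let $w_S$ be their sum. Either $w_S\in C^\circ$, or some $f_i$ vanishes on all the periods, in which case $F_i$ is constant on $S$.

Choose $N$ larger than all these constants, and put
$$L=\{x\in W:\ x(j)\ge N\text{ for all }j\in\operatorname{supp}G,\ \ F_i(x)\ge N\text{ for all }i\}.$$
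We also take $N$ so large that Step 6 applies to every $x\in L$ and every $w_S\in C^\circ$. Let $\Delta'$ consist of the rules of $\Delta$ within $W$, together with a rule with empty body for each $x\in L$.

*Claim: $\operatorname{lfp}\Delta'\subseteq T$.*

Otherwise, take a smallest $\Delta'$-derivation of a point $z\notin T$, and let $S$ be one of the linear sets containing $z$. All other nodes of the derivation have values in $T$. Since $R\subseteq T$, some leaf uses one of the new rules. The $F_i$ do not decrease on the path from this leaf to the root, so $F_i(z)\ge N$ for all $i$. By the choice of $N$, this forces $w_S\in C^\circ$.

By Step 6, we can move every leaf from $L$ into $R$ by adding a multiple of $w_S$. Monotonicity of $\Delta$ then gives $z+tw_S\in R$ for some $t$. But this point lies in $S$, which is disjoint from $T$. This proves the claim.

The map $x\mapsto(x,F_1(x),\dots,F_k(x))$ identifies $W$ with a space in $\mathbb N^{n+k}$. Its group is
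$$\{(g,f_1(g),\dots,f_k(g)):g\in G'\},$$
which has rank at most $r$. On this space, $\Delta'$ is monotone and $L$ is upward closed.

The set $L$ also meets every cell. Indeed, take $m\in M\cap C^\circ$ and add a multiple of $v_0$ to make it positive. Then $\theta+\delta_q+tm\in L$ for large $t$.

By Lemma 19, $\Delta'$ is good. By the claim, there is a semilinear $\Delta'$-closed set $I\subseteq T$. Since $\Delta(I)\subseteq\Delta(T)\subseteq W$, this set is also closed under $\Delta$. Together with Lemma 16, this shows that $\Delta$ is good. ∎

### 5.5 Proof of Theorem 1

It remains to prove $\mathrm H(d+1)$. Take a nested system with derivable constraints and $d+1$ distinct arities, the least being $a$. Let $T$ be a semilinear family containing its least model.

Let $U$ have one cell $\mathbb N^a$ for each predicate of arity $a$, with $G=\mathbb Z^a$. Replace the body atoms of arity $a$ by $\mathsf{In}$ and the heads of arity $a$ by $\mathsf{Out}$, recording the predicate as the state. This gives a module. Its rule set $\Delta$ is monotone, because every clause transfers the first $a$ coordinates. The set $R=\operatorname{lfp}\Delta$ is the part of the least model of arity $a$.

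Lemma 13, applied with $P=R$, gives a semilinear $S\supseteq R$ such that the ordinary predicates stay within $T$ when $\mathsf{In}$ is $S$. Proposition 17 gives a semilinear $\Delta$-closed set $I\subseteq S\cap T\cap U$.

Apply Lemma 13 again, with $P=I$ and $T_{\mathsf{Out}}=I$. The resulting semilinear sets for the ordinary predicates, together with $I$, form a model of the original system inside $T$. ∎

## 6. Applications

### 6.1 Valence automata

A *scoped grammar* has nonterminals $X$, each with a rank $r(X)\ge0$. A nonterminal generates triples $(x,w,y)$, where $w$ is a word and $x,y\in\mathbb N^{r(X)}$ are the initial and final counter values. There are three kinds of production.

- $X\to(w,\delta)$ generates $(x,w,x+\delta)$ whenever $x$ and $x+\delta$ are nonnegative. Here either $w$ is empty, or $w$ is a letter and $\delta=0$.
- $X\to YZ$, with all three ranks equal, composes a triple of $Y$ with a triple of $Z$.
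- $X\to[Y]$ calls $Y$ and shares the first $\min(r(X),r(Y))$ counters. Any further counters of $Y$ start and end at zero. Any further counters of $X$ are unchanged.

The start symbol has rank $0$, so it generates a language.

**Lemma 20.** *Emptiness is decidable for scoped grammars.*

*Proof.* By induction on derivations, the set of pairs $(x,y)$ generated by a nonterminal is closed under adding $(u,u)$ for $u\ge0$. Represent this set by a predicate of arity $2r(X)$, with the coordinates ordered as $x(1),y(1),x(2),y(2),\dots$

Productions of the first kind give clauses with empty body. A call gives a clause that copies the shared prefix of coordinates, so it has the transfer property. For $X\to YZ$, use
$$X(x_1+u,\ y_2+u')\leftarrow Y(x_1,y_1),\ Z(x_2,y_2),\quad y_1+u=x_2+u',\quad u,u'\ge0.$$
This clause is sound by the closure property above. It is complete, as we can take $u=u'=0$.

It also has the transfer property. An increment of $x_1$ or $y_2$ passes directly to the head. An increment of $y_1$ is matched by one of $u'$, and an increment of $x_2$ by one of $u$. So Theorem 1 applies. ∎

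*Proof of Theorem 2.* Undecidability in the presence of an induced $\mathsf{P4}$ or $\mathsf{C4}$ is [18, Theorem 3.1].

Suppose that $\Gamma^-$ has neither. By Wolk's theorem [16], each of its nonempty connected induced subgraphs has a vertex adjacent to all the others. So $\mathbb M\Gamma$ is effectively built from the trivial monoid by free products and by direct products with $\mathbb B$ or $\mathbb Z$ (see [18, 1]). Here $\mathbb B$ is the bicyclic monoid, which models one $\mathbb N$-counter.

By induction on this construction, we convert valence automata into equivalent scoped grammars. For the trivial monoid the languages are regular, and rank $0$ suffices.

*Products $M\times\mathbb B$.* View the automaton as one over $M$ that also reads its counter operations as letters, and take a scoped grammar for it. Give every nonterminal a new first counter, which is then shared by all calls. Replace the extra letters by the updates $\pm1$ of this counter. Finally, add a new start symbol of rank $0$ that calls the old one.

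*Products $M\times\mathbb Z$.* Simulate the $\mathbb Z$-counter by two $\mathbb N$-counters that count increments and decrements, and decrease them together at the end.

*Free products $M*N$.* We use [17, Lemma 2]; see also [18]. Every language over $M*N$ is effectively generated by a grammar in which each symbol $A$ may be rewritten to any word of a language $L_A$. Each $L_A$ is a finite union of languages accepted over $M$ or over $N$.

Scoped grammars are closed under union. So, by induction, $L_A$ has a scoped grammar with a start symbol $S_A$. Take disjoint copies of these grammars, and replace every production $X\to(A,0)$ by $X\to[S_A]$. Since $S_A$ has rank $0$, this call leaves the counters of $X$ unchanged. Hence the resulting scoped grammar generates the required language.

Lemma 20 now decides emptiness. ∎

### 6.2 Extended branching VASS

*Proof of Theorem 3.* An extended branching VASS [8] labels the nodes of a tree, from the leaves upwards, with a state and a vector in $\mathbb N^n$. Leaves receive constant vectors, and unary transitions add constant vectors. A binary transition computes
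$$z=\Big(y_1-\sum_k n_ke_{i_k}\Big)+\Big(y_2-\sum_k n_ke_{j_k}\Big)+\sum_k n_ke_{l_k}+\delta.$$
Here the vector $\delta$ and the finitely many triples $(i_k,j_k,l_k)$ are fixed, the numbers $n_k\in\mathbb N$ are arbitrary, and both brackets must be nonnegative.

Take one predicate of arity $n$ for each state. All these constraints are semilinear and have the transfer property. So Theorem 1 decides reachability.

Jacquemard, Segoufin and Dimino [8] reduce satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite data trees to this reachability problem. ∎

Theorem 3 also yields decidability of observational equivalence for the finitary fragment of ML that Cotton-Barratt, Murawski and Ong [6] proved equivalent to the same problem.
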